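\documentclass[reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator*{\Lim}{Lim}
\newcommand{\A}{\mathcal{A}}
\newcommand{\oW}{\overline{W}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Free energy of star-triangle models]
{The free energy of star-triangle models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The inversion relation method for the free energy of a solvable lattice
model rests on an analyticity assumption. This assumption is proved for a
general class of positive solutions of the star-triangle relation with
compact spin space. The proof uses reflection positivity on regular polygons
and requires neither the Bethe ansatz nor any knowledge of the phase diagram.
As an application, the Bazhanov--Sergeev formula is established for the
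model defined by the elliptic beta integral. The Fateev--Zamolodchikov
formula for the $\mathbb{Z}_N$-model is proved for all $N$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

For many solvable lattice models the free energy is known only through the
inversion relation method of Stroganov \cite{str}, Shankar \cite{sha}, and
Baxter \cite{bax:inv}. One observes that the Boltzmann weights with spectral
parameters $\theta$ and $-\theta$ are inverse to each other. One then
\emph{assumes} that the free energy continues from the physical interval to
a complex strip without singularities and inherits this property.
Two functional equations result, and they are easily solved.
The whole difficulty lies in the assumption.

Proofs of the resulting formulas have relied on additional structure.
Free fermions settle the Ising model \cite{ons}, also on isoradial graphs
\cite{btr}. A rigorous analysis of the Bethe equations settles the six-vertex
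model and the self-dual Potts models attached to it \cite{dghmt,dkkmt}.
These are the closest results known to us. In this paper we prove the
analyticity assumption itself, for a class of models that includes
models with continuous spins.

Our main example is built from the elliptic gamma function
$$
\Gamma(z)=\prod_{j,k\ge0}\frac{1-z^{-1}p^{j+1}q^{k+1}}{1-zp^jq^k},
\qquad |p|,|q|<1.
$$
For $|pq|<|z|<1$ it has the expansion
\begin{equation}\label{log-gamma}
\log\Gamma(z)=\sum_{k\ge1}\frac{z^k-(pq/z)^k}{d_k},\qquad
d_k=k(1-p^k)(1-q^k).
\end{equation}
A sign $\pm$ in an argument means the product over both choices.
We assume throughout that $pq>0$ and $p+q\in\mathbb{R}$. Thus $p$ and $q$ are
real of the same sign or complex conjugate, and $d_k>0$. The measure
\begin{equation}\label{measure}
d\mu(x)=\frac{(p;p)_\infty(q;q)_\infty}{2\pi\,\Gamma(x^{\pm2})}\,d\xi,
\qquad x=e^{i\xi},\quad 0\le\xi\le\pi,
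\end{equation}
where $(p;p)_\infty=\prod_{k\ge1}(1-p^k)$, is then positive. Spiridonov's
elliptic beta integral \cite{spi:beta}, \cite[Theorem 1]{spi:theta} reads
\begin{equation}\label{beta}
\int\prod_{j=1}^6\Gamma(t_jx^{\pm1})\,d\mu(x)
=\prod_{1\le j<k\le6}\Gamma(t_jt_k),
\qquad |t_j|<1,\quad \prod_{j=1}^6t_j=pq.
\end{equation}

Bazhanov and Sergeev \cite{bs} recognized (\ref{beta}) as a star-triangle
relation and called it the master solution. They obtained the free energy of
the corresponding model by the inversion relation method. Spiridonov
\cite{spi:stat} wrote their answer in terms of the second order elliptic
gamma function
$$
\Gamma_2(z)=\prod_{i,j,k\ge0}
\bigl(1-zp^{i+2k}q^{j+2k}\bigr)\bigl(1-z^{-1}p^{i+2k+3}q^{j+2k+3}\bigr).
$$
For later models of this kind, see \cite{kel,gk}. We know of no proof of the
Bazhanov--Sergeev formula, and our first result provides one.

\begin{theorem}\label{th:bs}
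Let $\sqrt{pq}<t<1$. Place a spin with the measure (\ref{measure}) at each
site of an $L\times L$ square of the square lattice. Give the vertical edges
the weight $\Gamma(tx^{\pm1}y^{\pm1})$ and the horizontal edges the weight
$\Gamma(\sqrt{pq}\,t^{-1}x^{\pm1}y^{\pm1})$. Then the partition function
$Z_L$, with free, fixed, or periodic boundary conditions, satisfies
\begin{equation}\label{f-bs}
\lim_{L\to\infty}\frac{\log Z_L}{L^2}
=\sum_{k\ge1}\frac{1-(pq)^k}{1+(pq)^k}\,\frac{t^{2k}+(pq/t^2)^k}{d_k}
=\log\frac{\Gamma_2(pqt^2)^2}{\Gamma_2(t^2)\,\Gamma_2(p^2q^2t^2)}.
\end{equation}
\end{theorem}

The second example is the self-dual $\mathbb{Z}_N$-model of Fateev and
Zamolodchikov \cite{fz}. Its spins belong to $\mathbb{Z}/N\mathbb{Z}$, and an
edge whose spins differ by $k$, $0\le k<N$, has the weight
\begin{equation}\label{w-fz}
W_\theta(k)=\prod_{j=1}^{k}
\frac{\sin\frac{(2j-1)\pi-\theta}{2N}}{\sin\frac{(2j-1)\pi+\theta}{2N}}.
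\end{equation}
For $N=2,3,4$ it is an Ising, Potts, and Ashkin--Teller model, respectively.
For general $N$ the formula below was found in \cite{fz} by the inversion
relation method. It is supported by Bethe ansatz calculations that use the
string hypothesis \cite{alb}, but we know of no proof for $N\ge5$.

\begin{theorem}\label{th:fz}
Let $N\ge2$ and $0<\theta<\pi$. For the square lattice with the horizontal
weights $W_\theta$ and the vertical weights $W_{\pi-\theta}$ given by
(\ref{w-fz}), we have
\begin{equation}\label{f-fz}
\lim_{L\to\infty}\frac{\log Z_L}{L^2}=\int_0^\infty
\frac{\sinh\frac{\theta x}{2}\,\sinh\frac{(\pi-\theta)x}{2}\,
\sinh\frac{(N-1)\pi x}{2}}
{\cosh^2\frac{\pi x}{2}\,\cosh\frac{N\pi x}{2}}\,\frac{dx}{x}.
\end{equation}
\end{theorem}

Both statements follow from Theorem \ref{th:main} below. Two steps of its proof have analogues in
\cite{spi:theta}. The first is to transform a multiple integral by applying
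the beta integral to its variables in different orders. On a lattice this is
Baxter's $Z$-invariance \cite{bax:z}. The second is to identify a function of
gamma type from its difference equations by the Liouville theorem.
The missing link between them is analyticity, which we obtain as follows.
We put the model on a regular polygon with many sides, tiled by rhombi.
By $Z$-invariance, the partition function does not depend on the tiling,
so the model has the exact symmetry of the polygon.
Reflection positivity then forces correlations at the centre to be Laplace
transforms in the angle, and the angle is the spectral parameter.

The picture of rotations as a semigroup is that of Baxter's corner transfer
matrices \cite{bax:book,jm}, where the analytic properties are postulated.
Reflection positivity for lattice systems is developed in \cite{fils}, and
its relation to analyticity on a circle in \cite{kl}. The star-triangle
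relation was used in a different way to prove asymptotic rotational
invariance of random-cluster models in \cite{dkkmo}.

\section{A general class of star-triangle models}

Let $X$ be a compact metric space with a finite positive measure $\mu$ of
full support, and put $\langle u,v\rangle=\int uv\,d\mu$. Let
$\A\subset C(X)$ be a continuously embedded unital Banach algebra with a
Schauder basis, on which complex conjugation acts isometrically. Its
projective tensor powers $\A_k$ are then algebras of functions on $X^k$.
If $X$ is finite, we take $\A=C(X)$. We denote by $\mathcal{B}$ the space of
bounded bilinear forms on $\A$ and write $a^T(u,v)=a(v,u)$.

A function of $\theta$ is called \emph{regular} if it is holomorphic in the
strip $|\Re\theta|<\pi$ and bounded in each narrower strip. A prime denotes
the derivative with respect to $\theta$.

\begin{definition}
Let $W_\theta(x,y)=W_\theta(y,x)>0$ for $0<\theta<\pi$, and let $\varphi$ be
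a smooth positive function on $(0,\pi)$. Put $\oW_\theta=W_{\pi-\theta}$ and
$M_\theta=\oW_\theta/\varphi(\theta)$. The model is called
\emph{admissible} if the following conditions hold.

1) For $\alpha,\beta>0$ with $\alpha+\beta<\pi$, we have the star-triangle
relation
\begin{equation}\label{str}
\int M_\alpha(x,z)W_{\alpha+\beta}(z,y)M_\beta(z,x')\,d\mu(z)
=W_\beta(x,y)M_{\alpha+\beta}(x,x')W_\alpha(x',y).
\end{equation}

2) For $0<\theta<\pi$ and each nonzero real measure $\nu$, we have
$\iint W_\theta\,d\nu\,d\nu>0$.

3) $W_\theta$ extends to a regular function with values in $\A_2$ such that
$W_0=1$ and $W_\theta W_{-\theta}=1$ pointwise.

4) There is a regular function $\mathfrak{m}_\theta$ with values in
$\mathcal{B}$ such that $\mathfrak{m}_{-\theta}=\mathfrak{m}_\theta^T$ and
\begin{equation}\label{log-der}
\langle u,M'_\theta(\cdot,y)\rangle
=\mathfrak{m}_\theta\bigl(u,M_\theta(\cdot,y)\bigr),
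\qquad 0<\theta<\pi,\quad u\in\A,\quad y\in X.
\end{equation}
\end{definition}

Condition 4) is an infinitesimal form of the operator relation
$M_\theta M_{-\theta}=1$. Indeed, let $X$ be finite, and suppose that the
operator $M_\theta$ extends to a regular function satisfying this relation.
Differentiation gives $M'_{-\theta}M_\theta=M_{-\theta}M'_\theta$, so
condition 4) holds with
\begin{equation}\label{m-finite}
\mathfrak{m}_\theta(u,v)=\langle u,M'_\theta M_{-\theta}v\rangle.
\end{equation}

Let $f(\theta)=\lim L^{-2}\log Z_L$ for the square lattice with horizontal
weights $W_\theta$ and vertical weights $\oW_\theta$. Since the weights are
bounded above and away from zero, this limit exists, does not depend on the
boundary conditions, and is continuous in $\theta$. Turning the lattice
through a right angle gives $f(\pi-\theta)=f(\theta)$.

\begin{theorem}\label{th:main}
For an admissible model, $f-\log\varphi$ extends to an odd holomorphic
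function in the strip $|\Re\theta|<\pi$ with regular derivative.
No other function satisfying $f(\pi-\theta)=f(\theta)$ has this property.
\end{theorem}

The second statement is the Liouville argument. The difference $d$ of two
solutions is odd and satisfies $d(\pi-\theta)=d(\theta)$. Hence it extends to
an entire function with $d(\theta+\pi)=-d(\theta)$. Its derivative is bounded
and antiperiodic, so $d'=0$ and $d=0$. The first statement is proved in the
next three sections and Appendix A.

\section{Partition functions on rhombus tilings}

Consider a polygon tiled by rhombi of unit side. Put a spin on each side of
each rhombus; these sides will be called segments. To a corner of angle
$\alpha$ assign the weight $W_{\pi-\alpha}(x,y)$, where $x,y$ are the spins on
the two segments forming the corner. The partition function is the integral
of the product of all weights. Boundary spins are integrated as well, unless
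they are displayed as arguments.

Cutting a tiling along $l$ segments changes the logarithm of the partition
function by $O(l)$, with a constant depending only on the set of angles.
A tiling by translates of one rhombus with angles $\theta$ and $\pi-\theta$
gives the square lattice, with two sites per rhombus. By the usual
subadditivity argument, for a $k\times l$ parallelogram we obtain
\begin{equation}\label{par}
\log Z=2kl\,f(\theta)+O(k+l).
\end{equation}

A \emph{flip} replaces three rhombi filling a hexagon by the other three.
Any two rhombus tilings of a simple polygon are connected by flips
\cite{ken}. To see the effect of a flip, divide each rhombus into four
\emph{small} rhombi. The spins occupy one colour class of the vertices of the
resulting bipartite graph. Each small rhombus has spins at two opposite
vertices and carries the weight $W_\beta$, where $\beta$ is its angle at
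these vertices.

For small rhombi a flip is exactly (\ref{str}). It multiplies the partition
function by a positive constant or by its inverse, according to whether a
spin is created or removed, and the constant depends only on the three
directions involved. A flip of unit rhombi is a composition of such flips,
all with the same three directions, and it preserves the number of spins.
Therefore it does not change the partition function, for any fixed values of
the spins on the boundary of the hexagon.

Let $n\ge8$ be a power of $2$ and $e_j=e^{\pi ij/n}$. The numbers
$e_0,\dots,e_{n-1}$ are linearly independent over $\mathbb{Z}$. For a box
$B=\prod_{j=0}^{n-1}[a_j,b_j]$ with integer vertices, put
$P(B)=\sum_j[a_j,b_j]e_j$. In particular, $P_m=P([-m,m]^n)$ is a regular
$2n$-gon centred at $0$. In a tiling of $P(B)$, the rhombi having a side
parallel to $e_j$ form $b_j-a_j$ disjoint chains, called tracks, each running
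from one side of the polygon to the opposite side.

\begin{theorem}\label{th:tiling}
Let $C$ be either a polygon $P(B)$ with $B\subset[-m,m]^n$, or a path of two
segments. Remove $C$ from $P_m$ in the first case, and cut $P_m$ along $C$ in
the second. The partition function of the resulting region, as a function of
the spins on its inner boundary, is the same for all tilings of $P_m$
containing $C$.
\end{theorem}

\begin{proof}
Suppose that some track, with segments parallel to $e_j$, contains no segment
of $C$. Then $C$ lies on one side of it, and we may take it to be the
outermost track of its family on the other side. This track and the rhombi
beyond it form a simple polygon whose interior does not meet $C$. That
polygon has a second tiling, in which the track runs along the boundary of
$P_m$ and the other rhombi are shifted by $\pm e_j$. We pass to it by flips,
set the track aside, and repeat with the smaller polygon.

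Taking the tracks in a fixed order, we reach a tiling that depends only on
$C$ outside $P(B')$, where $B'$ is the smallest box containing the vertices
of $C$. In the first case $P(B')=C$. In the second, $P(B')$ is a single
rhombus or $C$ itself.
\end{proof}

Let $Z$ be the partition function of $P_m$, and let $G_B$ be that of
$P_m\setminus P(B)$ divided by $Z$. By Theorem \ref{th:tiling}, the spins in
any tiling of $P(B)$ have a well-defined joint distribution. Its density is
$G_B$ times the product of the weights inside $P(B)$. We denote expectations
by $\mathbb{E}$. They are invariant under all symmetries of the regular
polygon $P_m$.

Each argument of $G_B$ enters at most two weights, taken from a finite list
of positive continuous functions. Hence the oscillation of $\log G_B$ is
bounded by a multiple of the perimeter of $P(B)$. For fixed $n$ and a fixed
shape of $B$, the functions $G_B$ are uniformly bounded and equicontinuous,
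whatever $m$ and the position of $B$ may be. We write $\Lim$ for limits along
a fixed free ultrafilter on the positive integers. A limit in $n$ is taken
over powers of $2$.

Finally, we describe the reflection in the imaginary axis. Fix $0\le r<m$ and
put $B_0=\{0\}\times[-r,r]^{n-1}$. Cover the part of the axis lying in $P_m$
by a chain. It consists of $P(B_0)$ followed, both upwards and downwards, by
$m-r$ vertical segments, $m-r$ rhombi with sides $e_{n/2\pm1}$, $m-r$ rhombi
with sides $e_{n/2\pm2}$, and so on, the last ones having sides
$e_1,e_{n-1}$.

Let $\gamma$ be the left boundary of the chain. We regard the partition
function of the chain as a kernel $K$ between the spins on $\gamma$ and those
on its mirror image. A vertical segment contributes the identity operator,
and a rhombus contributes a kernel
\begin{equation}\label{rhombus}
W_\theta(x,y)\,\oW_\theta(x,x')\,\oW_\theta(y,y')\,W_\theta(x',y'),
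\end{equation}
which is positive semidefinite by condition 2). The polygon $P(B_0)$ has a
mirror symmetric tiling whose axis is covered by segments and rhombi in the
same way, so its kernel $K_0$ is positive semidefinite too. Thus $K$ is
positive semidefinite.

\section{Analytic continuation in the angle}

We call an angle \emph{dyadic} if it is a dyadic rational multiple of $\pi$.
Let $\alpha\in(0,2\pi)$ be dyadic and let $n$ be large. Cut $P_m$ along the
segments $\sigma=[0,1]$ and $\sigma'=[0,e^{i\alpha}]$. Each of their spins is
replaced by two, $x^\pm$ on $\sigma$ and $y^\pm$ on $\sigma'$, where the plus
sign refers to the counterclockwise side. Let
$D_\alpha(x^+,x^-;y^+,y^-)\in\A_4$ be the resulting partition function
divided by $Z$. For $a,b\in\mathcal{B}$ we apply $a$ to the variables $x^\pm$
and $b$ to the variables $y^\pm$, and define
$$
c_{a,b}(\alpha)=\Lim_{n}\Lim_{m}\,(a\otimes b)(D_\alpha).
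$$

\begin{theorem}\label{th:angle}
The function $c_{a,b}$ is well defined and extends holomorphically to the
strip $0<\Re\alpha<2\pi$. For every $\eta>0$ there is a constant $C_\eta$
such that
\begin{equation}\label{c-bound}
|c_{a,b}(\alpha)|\le C_\eta\|a\|\,\|b\|,\qquad
2\eta\le\Re\alpha\le2\pi-2\eta.
\end{equation}
Moreover, $c_{a,b}(2\pi-\alpha)=c_{a^T,b^T}(\alpha)$.
\end{theorem}

\begin{proof}
First we prove (\ref{c-bound}) for dyadic $\alpha$. We may assume that $\eta$
is small and dyadic. There is a tiling of $P_m$ in which the four rhombi
adjacent to $\sigma$ and $\sigma'$ have the angle $\eta$ at the origin.
Indeed, tilings arise as duals of generic arrangements of straight lines,
with $2m$ lines perpendicular to each $e_j$ \cite{deb}. We take $m$ lines of
each family on each side of the origin. We choose them so that the cell
containing the origin has consecutive sides with outer normals in the
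directions $-\eta,0,\eta$, and likewise $\alpha-\eta,\alpha,\alpha+\eta$.

In this tiling $x^\pm$ enters only through a factor
$\psi^\pm=W_\eta(\cdot,z_1^\pm)W_{\pi-\eta}(\cdot,z_2^\pm)$, where
$z_{1,2}^\pm$ are neighbouring spins. Similarly, $y^\pm$ enters through a
factor $\chi^\pm$. Hence
$$
(a\otimes b)(D_\alpha)=\mathbb{E}\left[
\frac{a(\psi^+,\psi^-)}{\langle\psi^+,\psi^-\rangle}\,
\frac{b(\chi^+,\chi^-)}{\langle\chi^+,\chi^-\rangle}\right].
$$
The norms of $\psi^\pm,\chi^\pm$ in $\A$ are bounded, and the denominators
are bounded away from zero, by constants depending only on $\eta$.
This gives the estimate uniformly in $n$ and $m$.

Now take the chain of the previous section with $r=0$. Any segment from the
origin that points into the left half-plane belongs to a tiling of the part
of $P_m$ to the left of $\gamma$. For the horizontal segment, we place a
track with horizontal segments next to $\gamma$. For the segment $[0,e_j]$
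with $n/2<j<n$, we move the first step $e_j$ of $\gamma$ after the origin
back to the origin. It passes only steps $e_k$ with $k<j$, so each
transposition sweeps a rhombus on the left of the path. We then continue to
sort the steps, and add the tracks with horizontal segments last.
Segments pointing downwards are treated symmetrically.

Let $\alpha_1,\dots,\alpha_l\in(0,\pi)$ be dyadic and
$a_1,\dots,a_l\in\mathcal{B}$. Cut the left part along the segment with
direction $\pi/2+\alpha_k$ and apply $a_k$. This gives a function $\Psi_k$ of
the spins on $\gamma$. The mirror image of this construction, with the form
$a_k^*(u,v)=\overline{a_k(\bar v,\bar u)}$, gives $\overline{\Psi}_k$.
By Theorem \ref{th:tiling} and the rotational symmetry of $P_m$,
$$
(a_j^*\otimes a_k)(D_{\alpha_j+\alpha_k})
=Z^{-1}\langle\overline{\Psi}_j,K\Psi_k\rangle.
$$
Since $K$ is positive semidefinite, we obtain
\begin{equation}\label{hankel}
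\sum_{j,k}c_{a_j^*,a_k}(\alpha_j+\alpha_k)\ge0.
\end{equation}

Take all $a_k$ to be multiples of one form $a$, and put $c=c_{a^*,a}$.
By (\ref{hankel}) with $l\le2$, the function $c$ is nonnegative and midpoint
convex on the dyadic angles. Therefore it extends continuously to $(0,2\pi)$,
and the kernel $c(\alpha+\alpha')$ remains positive semidefinite.
By Widder's theorem \cite{wid}, a continuous function with this property is a
bilateral Laplace transform:
$$
c(\alpha)=\int_{\mathbb{R}}e^{-\alpha s}\,d\nu(s),\qquad\nu\ge0,\quad
0<\alpha<2\pi.
$$
So $c$ is holomorphic in the strip and $|c(\alpha)|\le c(\Re\alpha)$.
Polarization gives the continuation of $c_{a,b}$ and the bound
(\ref{c-bound}). The last statement follows from the reflection of $P_m$ in
the real axis, which exchanges the two sides of each cut.
\end{proof}

\section{The inversion relation}

Theorem \ref{th:angle} concerns the centre of the polygon. To relate it to
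the free energy, we need to know that nearby places look the same. This is
not automatic, because we do not assume uniqueness of the Gibbs state.

\begin{theorem}\label{th:trans}
For fixed $n$, the function $\Lim_mG_B$ does not change when the box $B$ is
translated by a vector of $\mathbb{Z}^n$.
\end{theorem}

The proof is given in Appendix A.

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $\theta\in(0,\pi)$ be dyadic, and let $Q$ be the rhombus spanned by
$\sigma=[0,1]$ and $\sigma'=[0,e^{i(\pi-\theta)}]$. Denote by $x$ and $y$ the
spins on $\sigma$ and $\sigma'$, and by $z$ the spin on the side opposite to
$\sigma'$. The two corners of $Q$ on $\sigma$ have the weights
$W_\theta(x,y)$ and $\oW_\theta(x,z)$. Put
$$
H(\theta)=\Lim_n\Lim_m\,\mathbb{E}\bigl[\partial_\theta\log
\bigl(W_\theta(x,y)\oW_\theta(x,z)\bigr)\bigr].
$$

First we show that $H-\varphi'/\varphi$ extends to an even regular function.
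Let $\ell_\theta=W'_\theta W_{-\theta}$, which is even and regular by
condition 3). For $y\in X$ define a bilinear form by
$$
\Phi_{\theta,y}(\psi^+,\psi^-)=\langle\ell_\theta(\cdot,y)\psi^+,\psi^-\rangle
+\mathfrak{m}_\theta\bigl(W_\theta(\cdot,y)\psi^-,\,
W_{-\theta}(\cdot,y)\psi^+\bigr).
$$
By condition 4), $\Phi_{-\theta,y}=\Phi_{\theta,y}^T$.

In a tiling containing $Q$, the factor depending on $x^+$ is
$\psi^+=W_\theta(\cdot,y)\oW_\theta(\cdot,z)$. For this $\psi^+$, formula
(\ref{log-der}) gives
$$
\Phi_{\theta,y}(\psi^+,\psi^-)=\int\psi^+(x)\psi^-(x)\,
\partial_\theta\log\bigl(W_\theta(x,y)M_\theta(x,z)\bigr)\,d\mu(x).
$$
Hence the expectation in the definition of $H$, diminished by
$\varphi'/\varphi$, equals
\begin{equation}\label{pairing}
\int\Phi_{\theta,y}\bigl(D_{\pi-\theta}(\cdot,\cdot\,;y,y)\bigr)\,d\mu(y).
\end{equation}

Since $W_{\pm\theta}$ and $\ell_\theta$ are regular with values in $\A_2$,
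the function $y\mapsto\Phi_{\theta,y}$ is an element of the projective tensor
product $\mathcal{B}\hat\otimes\A$, and this element is regular in $\theta$.
For $g\in\A$ let $b_g(u,v)=\langle gu,v\rangle$, a symmetric form.
By Theorem \ref{th:angle}, the map
$a\otimes g\mapsto c_{a,b_g}(\pi-\theta)$ is a bounded functional on
$\mathcal{B}\hat\otimes\A$, also regular in $\theta$. The limit of
(\ref{pairing}) is the value of this functional at $\Phi_\theta$, so it is
regular. It is even, because replacing $\theta$ by $-\theta$ transposes the
form $a$ both in $\Phi_\theta$ and in the functional.

Next we show that $f'=H$. Take a $k\times k$ parallelogram $P(B)$ tiled by
translates of $Q$. Let $S_\vartheta$ be the sum of the logarithms of its
weights, with $\theta$ replaced by $\vartheta$. The oscillation of $\log G_B$
is $O(k)$ for fixed $n$, so Jensen's inequality and (\ref{par}) give
$$
\mathbb{E}[S_\vartheta-S_\theta]\le
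\log\mathbb{E}\,e^{S_\vartheta-S_\theta}
=2k^2\bigl(f(\vartheta)-f(\theta)\bigr)+O(k).
$$
Let $m\to\infty$. By Theorem \ref{th:trans} and the rotational symmetry,
all corners with the same angle then have the same distribution of spins.
Divide by $2k^2$, let $k\to\infty$, and take the limit in $n$.
By Taylor's formula,
$$
f(\vartheta)-f(\theta)\ge(\vartheta-\theta)H(\theta)-C(\vartheta-\theta)^2,
$$
with $C$ uniform on compact subintervals of $(0,\pi)$. For dyadic
$\vartheta$ we can interchange $\theta$ and $\vartheta$. Since $f$ and $H$
are continuous, the two inequalities imply $f'=H$ on $(0,\pi)$.

It remains to check that $f(\theta)-\log\varphi(\theta)\to0$ as
$\theta\to0$. This difference is the free energy for the weights $W_\theta$
and $M_\theta$. As $W_\theta\to1$ uniformly, it differs by $o(1)$ from the
logarithm of the largest eigenvalue of $M_\theta$. Fix $\beta,y,x'$ and put
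\begin{equation}\label{u-theta}
u_\theta=W_{\theta+\beta}(\cdot,y)\,M_\beta(\cdot,x')>0.
\end{equation}
By (\ref{str}), $M_\theta u_\theta/u_\theta\to1$ uniformly. The largest
eigenvalue lies between the minimum and the maximum of this ratio, so it
tends to $1$. Thus $f-\log\varphi$ is the primitive of an even regular
function that vanishes at $0$.
\end{proof}

\section{The elliptic beta integral model}

\begin{proof}[Proof of Theorem \ref{th:bs}]
Let $X$ be the half-circle with the measure (\ref{measure}). Write
$pq=e^{-2\pi\lambda}$ and $t=e^{-\lambda\theta}$, and put
$$
\oW_\theta(x,y)=\Gamma(tx^{\pm1}y^{\pm1}),\qquad
\varphi(\theta)=\Gamma(t^2).
$$
Then $W_\theta$ is the horizontal weight in the theorem. By
(\ref{log-gamma}),
\begin{equation}\label{log-w}
\log W_\theta(x,y)=\sum_{k\ge1}
\frac{2e^{-k\pi\lambda}\sinh k\lambda\theta}{d_k}\,
(x^k+x^{-k})(y^k+y^{-k}).
\end{equation}
Let $\A$ consist of the series $u=\sum_{k\in\mathbb{Z}}u_kx^k$ with
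$u_k=u_{-k}$ and $\|u\|=\sum(1+|k|)^2|u_k|<\infty$. We check that the model
is admissible.

Condition 1) is (\ref{beta}) with the parameters
$$
e^{-\lambda\alpha}x^{\pm1},\qquad e^{-\lambda\beta}x'^{\,\pm1},\qquad
e^{-\lambda(\pi-\alpha-\beta)}y^{\pm1},
$$
together with $\varphi(\theta)\varphi(\pi-\theta)=1$. Condition 3) is clear
from (\ref{log-w}). For $0<\theta<\pi$ the coefficients in (\ref{log-w}) are
positive. So $W_\theta$ is a sum of positive semidefinite kernels, among
which are positive multiples of all powers of $(x+x^{-1})(y+y^{-1})$.
A measure with $\iint W_\theta\,d\nu\,d\nu=0$ therefore annihilates all
polynomials in $x+x^{-1}$. This proves condition 2).

For condition 4) we first show that
\begin{equation}\label{generator}
\mathfrak{h}(u,v)=\lim_{\delta\to0^+}
\frac{\langle u,M_\delta v\rangle-\langle u,v\rangle}{\delta}
\end{equation}
exists for $u,v\in\A$, and that the quotient is bounded by $C\|u\|\,\|v\|$
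for small $\delta$. Take $u_\delta$ from (\ref{u-theta}). By (\ref{str}), the
ratio $\rho_\delta=M_\delta u_\delta/u_\delta$ is smooth in $\delta$, and
$\rho_0=1$. With $U=u/u_\delta$ and $V=v/u_\delta$, the symmetry of
$M_\delta$ gives
\begin{multline*}
\langle u,M_\delta v\rangle=\langle u,\rho_\delta v\rangle\\
-\frac12\iint M_\delta(x,z)u_\delta(x)u_\delta(z)
\bigl(U(x)-U(z)\bigr)\bigl(V(x)-V(z)\bigr)\,d\mu(x)\,d\mu(z).
\end{multline*}
Let $x=e^{i\xi}$ and $z=e^{i\zeta}$. Near the unit circle, the only
singularity of $\Gamma$ is the simple pole at $1$. Hence
$M_\delta(x,z)/\delta$ converges for $x\ne z$ and is at most
$C(\cos\xi-\cos\zeta)^{-2}$. On the other hand,
$|\cos k\xi-\cos k\zeta|\le k^2|\cos\xi-\cos\zeta|$, so that
$$
|U(x)-U(z)|\le C\|u\|\,|\cos\xi-\cos\zeta|,
$$
and similarly for $V$. The dominated convergence theorem proves the claim.
The form $\mathfrak{h}$ is symmetric.

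Now we differentiate the star-triangle relation at the point where one weight
is the identity operator, a device going back to Sutherland \cite{sut}.
In (\ref{str}) set $\alpha=\delta$ and $\beta=\theta$, multiply by
$u(x)W_{-\theta}(x,y)$, and integrate over $x$. With
$v=M_\theta(\cdot,x')$, the derivative at $\delta=0$ is
$$
\mathfrak{h}\bigl(W_{-\theta}(\cdot,y)u,\,W_\theta(\cdot,y)v\bigr)
+\langle u,\ell_\theta(\cdot,y)v\rangle
=\langle u,M'_\theta(\cdot,x')\rangle+\ell_0(x',y)\langle u,v\rangle.
$$
Average over $y$ on the unit circle. By (\ref{log-w}), the terms containing
$\ell$ disappear, and we obtain (\ref{log-der}) with
$$
\mathfrak{m}_\theta(u,v)=\frac1{2\pi}\int_0^{2\pi}
\mathfrak{h}\bigl(W_{-\theta}(\cdot,e^{i\psi})u,\,
W_\theta(\cdot,e^{i\psi})v\bigr)\,d\psi.
$$
This form is regular in $\theta$ and satisfies
$\mathfrak{m}_{-\theta}=\mathfrak{m}_\theta^T$.

Let $f_0(\theta)$ be the series in (\ref{f-bs}). It is invariant under
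$\theta\to\pi-\theta$, which exchanges $t^2$ and $pq/t^2$. Subtracting
(\ref{log-gamma}) at $z=t^2$, we find
$$
f_0(\theta)-\log\varphi(\theta)
=\sum_{k\ge1}\frac{4(pq)^k\sinh2k\lambda\theta}{d_k\,(1+(pq)^k)},
$$
which is odd and regular. Theorem \ref{th:main} gives $f=f_0$. The second
equality in (\ref{f-bs}) follows from the expansion
$$
\log\Gamma_2(z)=-\sum_{k\ge1}\frac{z^k+(p^3q^3/z)^k}{d_k\,(1-(pq)^{2k})}.
\qedhere
$$
\end{proof}

\section{The Fateev--Zamolodchikov model}

\begin{proof}[Proof of Theorem \ref{th:fz}]
Let $\mu$ be the counting measure on $\mathbb{Z}/N\mathbb{Z}$. We use two
facts from \cite{fz}. The weights (\ref{w-fz}) satisfy (\ref{str}) up to a
factor independent of the spins, and they are self-dual:
\begin{equation}\label{dual}
\sum_k\oW_\theta(k)\,e^{2\pi ijk/N}=\varphi(\theta)W_\theta(j),\qquad
\varphi(\theta)=\sum_k\oW_\theta(k).
\end{equation}
Thus $M_\theta$ is a circulant matrix with the eigenvalues $W_\theta(j)$.
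Regard both sides of (\ref{str}) as matrices in $x,x'$. They have the same
determinant, so the positive factor between them equals $1$.
The eigenvalues $W_\theta(j)$ are regular, are positive for $0<\theta<\pi$,
and satisfy $W_\theta W_{-\theta}=1$. Conditions 2) and 3) follow, and
condition 4) holds by (\ref{m-finite}).

The function $\varphi$ is rational in $e^{i\theta/N}$ and bounded as
$\operatorname{Im}\theta\to\pm\infty$. Its poles are among those of
$\oW_\theta$, which are simple and lie at $\theta=2\pi j$,
$1\le j\le N/2$, modulo $2\pi N$. All of them occur, because
$M_\theta=\oW_\theta/\varphi$ is finite there. Fourier inversion in
(\ref{dual}) gives $\varphi(\theta)\varphi(\pi-\theta)=N$, which locates the
zeros and fixes the normalization:
$$
\varphi(\theta)=\sqrt N\prod_{1\le j\le N/2}
\frac{\sin\frac{(2j-1)\pi+\theta}{2N}}{\sin\frac{2j\pi-\theta}{2N}},
\qquad\varphi(0)=1.
$$
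In particular, $\varphi'/\varphi$ is regular.

The product formula for the sine yields, for $|b|<\min(a,\pi-a)$,
$$
\log\frac{\sin(a+b)\sin(a-b)}{\sin^2a}
=-4\int_0^\infty\frac{\sinh^2\frac{bx}2\,\cosh(\frac\pi2-a)x}
{\sinh\frac{\pi x}2}\,\frac{dx}x.
$$
Apply this to each factor of $\varphi(\theta)\varphi(-\theta)$, replace $x$
by $2Nx$, and sum the resulting alternating geometric progression. We get
$$
\log\bigl(\varphi(\theta)\varphi(-\theta)\bigr)=-2\int_0^\infty
\frac{\sinh^2\frac{\theta x}2\,\sinh\frac{(N-1)\pi x}2}
{\cosh\frac{\pi x}2\,\cosh\frac{N\pi x}2}\,\frac{dx}x.
$$
The right-hand side equals $f_0(\theta)+f_0(-\theta)$, where $f_0$ is the
integral in (\ref{f-fz}). Hence $f_0-\log\varphi$ is odd.
Moreover, $f_0'$ is regular and $f_0(\pi-\theta)=f_0(\theta)$.
Theorem \ref{th:main} gives $f=f_0$.
\end{proof}

Compactness of the spin space, strict positivity of the weights, and their
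dependence on a single angle are all used in our argument. Therefore it does
not cover, as it stands, the Faddeev--Volkov, eight-vertex, or chiral Potts
models.

\appendix

\section{Proof of the translation invariance}

Here we prove Theorem \ref{th:trans}. By the rotational symmetry, it suffices
to consider translations by $e_0$. Fix $r,w\ge1$ and put
$B_j=[j,j+w]\times[-r,r]^{n-1}$. Every box, together with its translate by
$e_0$, lies in boxes of this form that differ by the same translation.
Therefore it is enough to show that $\Lim_mG_{B_j}$ does not depend on $j$.
Constants below may depend on $n,r,w$, but not on $m$ or $j$.

We use the chain, the path $\gamma$, and the kernel
$K=K_-\otimes K_0\otimes K_+$ of Section 3, where $K_-$ and $K_+$ correspond
to the parts below and above $P(B_0)$. Let $\mathcal{H}$ be the Hilbert space
defined by the form $\langle\bar u,Kv\rangle$ on functions of the spins on
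$\gamma$. Let $T$ be the transfer operator of one track with horizontal
segments running along $\gamma$, with its two end spins integrated.

The kernel $KT$ is the partition function of a mirror symmetric region, so
$T$ is symmetric on $\mathcal{H}$. We claim that $T$ is also nonnegative.
Tile the same region symmetrically by small rhombi, placing one half of the
track on each side of the rhombi and segments that cover the axis. This
shifts their vertices by $e_0/2$ and exchanges their colours. Every small
rhombus crossing the axis now has both of its spins on the axis. After the
spins on the axis are fixed, the two halves of the region do not interact.
Hence $KT$ is positive semidefinite.

We also recall a standard fact. A bounded operator $S$ on $L^2$ that is
symmetric for a bounded nonnegative form has norm, with respect to this form,
at most its spectral radius. This follows by iterating
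$\|Sv\|^2\le\|v\|\,\|S^2v\|$. In particular, $T$ is a bounded nonnegative
operator on $\mathcal{H}$, and $T^z$ is defined for $\Re z>0$.

Let $v_0\in\mathcal{H}$ be the partition function of the part of
$P(\{0\}\times[-m,m]^{n-1})$ to the left of $\gamma$. Put
$Z(k)=\|T^{k/2}v_0\|^2$. For integer $k$ this is the partition function of
the polygon with horizontal side $k$ and all other sides $2m$.
In particular, $Z(2m)=Z$. This polygon can be cut into the one with $k=0$ and
$n-1$ parallelograms of size $k\times2m$. By (\ref{par}),
$$
\log Z(k)=\log Z(0)+kF+O(m+k),\qquad F=4m\sum_{j=1}^{n-1}f(\pi j/n).
$$
By the spectral theorem, $\log Z(k)$ is convex for real $k>0$. A convex
function that varies by $O(m)$ on the integers of $[1,4m]$ has bounded slope
on $[m,3m]$. Therefore
\begin{equation}\label{slope}
|\log Z(k)-\log Z(2m)-(k-2m)F|\le C|k-2m|,\qquad m\le k\le3m.
\end{equation}

Write $G_{B_j}=G_{B_j}(\xi,\xi';y,y')$. Here $\xi,\xi'$ are the spins on the
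left and right boundaries of $P(B_j)$, and $y,y'\in X^w$ are those on its
upper and lower sides. Fix $y,y',\xi_0,\xi_1$ and put
$$
g_m(j)=\iint K_0(\xi_0,\xi)\,G_{B_j}(\xi,\xi';y,y')\,K_0(\xi',\xi_1)\,
d\mu(\xi)\,d\mu(\xi').
$$
These numbers are bounded uniformly in $j$ and $m$. Tile $P_m$ with $m+j$
complete tracks with horizontal segments to the left of $P(B_j)$, and
$m-j-w$ such tracks to its right. Then
\begin{equation}\label{g-m}
g_m(j)=Z(2m)^{-1}\,\mathcal{N}\bigl(T^{m+j}v_0,\,T^{m-j-w}v_0\bigr),
\end{equation}
where the bilinear form $\mathcal{N}$ does not depend on $j$.

This form is a tensor product of three factors. The middle factor has the
kernel $K_0(\cdot,\xi_0)K_0(\xi_1,\cdot)$, and it is bounded for the form
$K_0$ by the Schwarz inequality. The upper factor is $K_+$ composed with the
transfer operators of $w$ partial tracks, whose lower end spins are fixed at
the values $y$. Each of these operators is symmetric for $K_+$, for the same
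reason as $T$. Its $k$-th power is the partition function of a region which,
after adding end pieces independent of $k$, can be cut into parallelograms of
size $k\times(m-r)$. By (\ref{par}), its spectral radius is at most
$Ce^{F/2}$. The lower factor is treated in the same way. Thus the norm of
$\mathcal{N}$ on $\mathcal{H}\times\mathcal{H}$ is at most $Ce^{wF}$.

Formula (\ref{g-m}) now defines $g_m(z)$ as a holomorphic function for
$|\Re z|<m/4$, provided $m>4w$. By (\ref{slope}), with $s=\Re z$,
$$
|g_m(z)|\le Ce^{wF}\,
\frac{Z(2m+2s)^{1/2}\,Z(2m-2s-2w)^{1/2}}{Z(2m)}\le Ce^{C|s|}.
$$
By Montel's theorem, $g=\Lim_mg_m$ is an entire function satisfying the same
bound. It is also bounded on $\mathbb{Z}$.

Cartwright's theorem \cite[Theorem 10.2.1]{boa} states that a function of
exponential type in the right half-plane, of type less than $\pi$ along the
imaginary axis and bounded at the positive integers, is bounded on the
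positive real axis. We apply it to $g(z)$ and $g(-z)$. Then $g$ is bounded on
both coordinate axes, hence in each quadrant by the Phragm\'en--Lindel\"of
principle. So $g$ is constant.

We have shown that $K_0(\Lim_mG_{B_j})K_0$ does not depend on $j$. The
operator $K_0$ is a product of operators (\ref{rhombus}), each acting on two
variables. By condition 2), these are injective on continuous functions.
Hence $\Lim_mG_{B_j}$ does not depend on $j$, and Theorem \ref{th:trans} is
proved.

\end{document}
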